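\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Span}{\operatorname{span}}
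\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The local lifting property implies exactness]
{The local lifting property for full group \\ C$^*$-algebras implies exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable group whose full C$^*$-algebra has the local lifting property is exact. In particular, such a group embeds coarsely into a Hilbert space and satisfies the Novikov conjecture. More generally, a countable group is exact if and only if some unital crossed product by it, full or reduced, has the local lifting property. We also prove that the maximal and reduced uniform Roe algebras of a metric space with bounded geometry coincide if and only if the space has property~A. These results rest on a structure theorem: every space without property~A contains finite graphs with bounded edge lengths, large average degree and arbitrarily large girth.
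\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Kirchberg's paper \cite{Kir93} is concerned with two properties of group C$^*$-algebras. One is the local lifting property (LLP), which asks that every unital completely positive map into a quotient C$^*$-algebra can be lifted on each finite-dimensional operator system. The other is exactness. A countable group $\Gamma$ is called exact if the minimal tensor product with its reduced C$^*$-algebra $C^*_r(\Gamma)$ preserves short exact sequences. Exactness of groups has a geometric description: it is equivalent to Yu's property~A \cite{Yu00,HR00,GK02,Oz00}. Nothing comparable is known for the LLP of the full C$^*$-algebra $C^*(\Gamma)$. The problem of understanding which groups have it is discussed in \cite[Section~3]{Oz04} and in the introductions of \cite{ISW20,FFW26}.

Amenable groups and free groups have the LLP, by \cite{CE76} and \cite{Kir94}. Fournier-Facio and Willett \cite{FFW26} added many further examples, among them limit groups and finitely generated $3$-manifold groups.

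The known counterexamples come from three sources. The first is property~(T) and its relative version, as in the work of Thom \cite{Tho10} and of Ioana, Spaas and Wiersma \cite{ISW20}. The second is graphical small cancellation: Buss, Echterhoff and Willett \cite[Corollary~4.8]{BEW18} disproved the LLP for groups constructed by Osajda \cite{Os20}, whose Cayley graphs contain isometric copies of graphs of large girth. The third is the recent theorem of Ioana \cite{Ioa26} and, independently, Roydor \cite{Roy26} that $C^*(\F_2\times\F_2)$ fails the LLP.

Each of these arguments starts from a special structure inside the group. To our knowledge, the LLP alone was not known to imply any of the standard approximation properties of groups. Our main result is such an implication.

\begin{main}\label{main}
Let $\Gamma$ be a countable group. If $C^*(\Gamma)$ has the LLP, then $\Gamma$ is exact.
\end{main}

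The hypothesis concerns the full C$^*$-algebra and the conclusion the reduced one. The full algebra itself need not be exact, as $C^*(\F_2)$ shows. The converse of Theorem~\ref{main} is false, since $\F_2\times\F_2$ is exact.

By \cite{Yu00,HR00,Hig00}, Theorem~\ref{main} has the following consequence.

\begin{mcor}\label{novikov}
Let $\Gamma$ be a countable group such that $C^*(\Gamma)$ has the LLP. Then $\Gamma$ acts amenably on a compact space, embeds coarsely into a Hilbert space, and satisfies the Novikov conjecture.
\end{mcor}

Thus the LLP fails for Gromov's groups containing expanders in a weak sense \cite{Gr03}, and for every other non-exact group, however it is constructed. It is asked in \cite[Question~1.9]{FFW26} whether an infinite group with property~(T) can have the LLP. We do not settle this question. A negative answer would follow if the LLP implied the existence of a proper affine isometric action on a Hilbert space. Corollary~\ref{novikov} gives the non-equivariant form of that implication.

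If coefficients are allowed, the LLP characterizes exactness.

\begin{main}\label{crossed}
For a countable group $\Gamma$, the following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $\Gamma$ is exact.
\item The uniform Roe algebra $\ell^\infty(\Gamma)\rtimes_r\Gamma$ has the LLP.
\item There is an action of $\Gamma$ on a non-zero unital C$^*$-algebra $B$ such that $B\rtimes_{\max}\Gamma$ or $B\rtimes_r\Gamma$ has the LLP.
\end{enumerate}
\end{main}

With nuclearity in place of the LLP, this is the classical characterization of exactness from \cite{Oz00}. Theorem~\ref{main} is the case $B=\C$ of the implication $(3)\Rightarrow(1)$.

Our method also solves the weak containment problem for uniform Roe algebras. The general problem asks whether equality of the maximal and reduced C$^*$-algebras of an action, or of a groupoid, forces amenability; see \cite{AD02}. Matsumura \cite{Ma14} proved that it does for actions of exact groups on compact spaces, while Willett \cite{Wil15} gave a counterexample among \'etale groupoids. For the action of $\Gamma$ on its Stone--\v Cech compactification, exactness is the desired conclusion, so Matsumura's theorem gives no information. As far as we know, this case was open.

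\begin{main}\label{roe}
Let $X$ be a metric space with bounded geometry. The canonical map $C^*_{u,\max}(X)\rightarrow C^*_u(X)$ is injective if and only if $X$ has property~A. In particular, a countable group $\Gamma$ is exact if and only if
$\ell^\infty(\Gamma)\rtimes_{\max}\Gamma=\ell^\infty(\Gamma)\rtimes_r\Gamma$.
\end{main}

The ``if'' part is known \cite{SW13}. The converse complements the characterizations of property~A by operator norm localization \cite{Sa14} and by ghost operators \cite{RW14}.

All of these results are derived from the next theorem. Graphs of large girth are a basic source of spaces without property~A \cite{Wil11}. We show that they are present whenever property~A fails.

\begin{main}\label{girth}
Let $X$ be a metric space with bounded geometry and without property~A. For every integer $D\geq1$ there is $R>0$ with the following property. For every $\ell\in\N$, there is a finite graph $G$ with vertex set contained in $X$ such that
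\begin{enumerate}[label=(\arabic*)]
\item adjacent vertices of $G$ are at distance at most $R$ in $X$;
\item $G$ has no cycle of length at most $\ell$;
\item $G$ has average degree at least $D/2$ and maximal degree at most $8D$.
\end{enumerate}
\end{main}

\subsection*{Comments on the proof of Theorem~\ref{main}}
In \cite{ISW20,Ioa26}, the LLP is tested on asymptotic homomorphisms into matrix algebras. An arbitrary non-exact group offers no obvious supply of these. We use instead a completely positive map which is far from multiplicative and is built from finite subsets of the group.

Take graphs $G_n$ in $\Gamma$ as in Theorem~\ref{girth}, with $D$ large and girth tending to infinity. Put signs on their edges so that the signed adjacency matrices are bounded above by a constant times $\sqrt D$. On a tree, any choice of signs extends to a positive kernel, by multiplying the signs along paths and damping exponentially. On $G_n$, the same formula gives a kernel which is almost positive on every set of bounded cardinality. This holds no matter how the inclusion of $G_n$ in $\Gamma$ distorts distances, so no isometric or coarse embedding is needed. We obtain a unital completely positive map from $C^*(\Gamma)$ to a quotient of a product of matrix algebras.

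A local lift of this map would give a positive kernel on the whole of $G_n$ which is correlated with the signs. The reason is that the vertices of $G_n$ are elements of $\Gamma$, so every cycle of $G_n$ spells a relation of $\Gamma$. The correlation would be of order $D$ per vertex, while the choice of signs allows only order $\sqrt D$.

To prove Theorem~\ref{girth}, we start from finite subsets of $X$ in which no small set has small boundary. These exist by Elek's theorem \cite{El21}, which builds on \cite{BNSWW13,Sa14}. We then run a sparse percolation weighted by a high power of the random walk, and delete the short cycles. Percolation with respect to such powers goes back to Pak and Smirnova-Nagnibeda \cite{PS00}, and is used by Gaboriau and Lyons \cite{GL09} in their measurable solution of von Neumann's problem. Kun \cite{Kun13} proved a stronger form of Theorem~\ref{girth} for expanders, by means of the Lov\'asz local lemma. The contrast between local and global positivity on graphs of large girth is familiar from integrality gaps in combinatorial optimization \cite{CMM09}. The closest earlier operator algebraic result is \cite[Corollary~4.8]{BEW18}.

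Section~2 collects background material and proves two lemmas on positivity. Theorem~\ref{girth} is proved in Section~3, and the remaining results in Section~4.

\section{Preliminaries}

\subsection{Notation}
A metric space $(X,d)$ has \emph{bounded geometry} if, for every $r>0$, the balls of radius $r$ have uniformly bounded cardinality. Such a space is countable. We equip each countable group with a left-invariant metric whose balls are finite. A matrix $T=(T(x,y))_{x,y\in X}$ has \emph{finite propagation} if there is $r$ such that $T(x,y)=0$ whenever $d(x,y)>r$.

A scalar kernel is \emph{positive} if its restriction to every finite set is a positive semidefinite matrix. By the Schur product theorem, positive kernels $K,L$ on a finite set satisfy
\begin{equation}\label{schur}
\sum_{x,y}K(x,y)L(x,y)\geq0.
\end{equation}

Graphs have a non-empty vertex set and no loops or multiple edges. The average degree of a finite graph $G=(V,E)$ is $2|E|/|V|$. Its path metric $d_G$ takes the value $\infty$ between different components.

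\subsection{The local lifting property}
We write u.c.p.\ for unital completely positive.

\begin{definition}
A unital C$^*$-algebra $A$ has the \emph{LLP} if the following holds for every surjective $*$-homomorphism $q:C\rightarrow C'$ of unital C$^*$-algebras and every u.c.p.\ map $\Psi:A\rightarrow C'$. For each finite-dimensional operator system $\cS\subset A$, there is a u.c.p.\ map $\psi:\cS\rightarrow C$ with $q\circ\psi=\Psi|_{\cS}$.
\end{definition}

Nuclear C$^*$-algebras have the LLP \cite{CE76,Kir93}.

\subsection{Property A, uniform Roe algebras and crossed products}
We use the following form of the definition of property~A; see \cite[Section~5.5]{BO08} for its equivalence with the original one.

\begin{definition}
A metric space $X$ with bounded geometry has \emph{property~A} if, for all $r,\eta>0$, there is a positive kernel $k$ on $X$ of finite propagation such that $k(x,x)=1$ for all $x$, and $|1-k(x,y)|\leq\eta$ whenever $d(x,y)\leq r$.
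\end{definition}

For a unital C$^*$-algebra $B$, let $\C_u[X;B]$ be the $*$-algebra of $X\times X$ matrices of finite propagation whose entries lie in $B$ and are uniformly bounded. Put $\C_u[X]=\C_u[X;\C]$. The \emph{uniform Roe algebra} $C^*_u(X)$ is the closure of $\C_u[X]$ in $\bB(\ell^2X)$, and $C^*_{u,\max}(X)$ is the enveloping C$^*$-algebra of $\C_u[X]$. For a group $\Gamma$, these are the reduced and maximal crossed products of $\ell^\infty(\Gamma)$ by translation. We need two known facts.

\begin{theorem}\label{known}
\begin{enumerate}[label=(\arabic*)]
\item A countable group $\Gamma$ is exact if and only if it has property~A, if and only if $C^*_u(\Gamma)$ is nuclear \cite{Oz00}; see also \cite[Theorem~5.1.6]{BO08}.
\item If $X$ has property~A, then $C^*_{u,\max}(X)\rightarrow C^*_u(X)$ is an isomorphism \cite{SW13}.
\end{enumerate}
\end{theorem}

Let $\alpha$ be an action of $\Gamma$ on a unital C$^*$-algebra $B$. We denote by $u_g$ the canonical unitaries in the crossed products. The formula
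\begin{equation}\label{iota}
\iota(bu_g)(x,y)=
\begin{cases}\alpha_x(b)&\text{if }y=xg,\\ 0&\text{otherwise,}\end{cases}
\end{equation}
defines a unital $*$-homomorphism $\iota:B\rtimes_{\rm alg}\Gamma\rightarrow\C_u[\Gamma;B]$. Let $\lambda$ be the left regular representation and $\tau$ the canonical trace on $C^*_r(\Gamma)$. By Fell's absorption principle \cite[Proposition~4.1.7]{BO08}, there is a $*$-homomorphism
\begin{equation}\label{fell}
\Delta:B\rtimes_r\Gamma\rightarrow(B\rtimes_{\max}\Gamma)\otimes_{\min}C^*_r(\Gamma),
\qquad \Delta(bu_g)=bu_g\otimes\lambda_g.
\end{equation}

The next lemma is a standard variant of Stinespring's theorem.

\begin{lemma}\label{extension}
Let $\cA$ be either $\C_u[X]$ or $B\rtimes_{\rm alg}\Gamma$, and let $\cQ$ be a unital C$^*$-algebra. Let $\Phi:\cA\rightarrow\cQ$ be a unital linear map such that the matrix $(\Phi(a_i^*a_j))_{i,j}$ is positive for all $a_1,\ldots,a_p\in\cA$. Then $\Phi$ extends to a u.c.p.\ map on the enveloping C$^*$-algebra of $\cA$.
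\end{lemma}

\begin{proof}
The algebra $\cA$ is spanned by elements $a$ such that $1-a^*a=c^*c$ for some $c\in\cA$. In $B\rtimes_{\rm alg}\Gamma$, take $a=u_gb$ with $\|b\|\leq1$. In $\C_u[X]$, take the matrices with entries of modulus at most one and at most one non-zero entry in each row and column. These span $\C_u[X]$ by bounded geometry, and $1-a^*a$ is then a positive element of $\ell^\infty(X)$.

Represent $\cQ$ faithfully and unitally on a Hilbert space $\cH$. The form
$\langle a\otimes\xi,b\otimes\zeta\rangle=\langle\Phi(b^*a)\xi,\zeta\rangle$
on the algebraic tensor product $\cA\odot\cH$ is positive semidefinite. Left multiplication by each of the spanning elements is contractive for this form. Hence it defines a unital $*$-representation $\pi$ of $\cA$ by bounded operators on the separated completion. The isometry $W\xi=1\otimes\xi$ satisfies $\Phi=W^*\pi(\cdot)W$. This formula defines a u.c.p.\ map on the enveloping C$^*$-algebra, which takes values in $\cQ$ by continuity.
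\end{proof}

\subsection{Signed graphs}
A \emph{signing} of a finite graph $G=(V,E)$ is a function $\sigma:E\rightarrow\{-1,1\}$. The signed adjacency matrix $A_\sigma$ has entry $\sigma(\{x,y\})$ at $(x,y)$ if $\{x,y\}\in E$, and entry $0$ otherwise. We use the following theorem of Marcus, Spielman and Srivastava \cite[Section~5]{MSS15}.

\begin{theorem}\label{signing}
Let $m\geq2$. Every finite graph of maximal degree at most $m$ has a signing $\sigma$ such that all eigenvalues of $A_\sigma$ are at most $2\sqrt{m-1}$.
\end{theorem}

Suppose that $G$ has no cycle of length at most $\ell$, where $\ell\geq2$. Two vertices $x,y$ with $d_G(x,y)\leq\ell/2$ are then joined by a unique geodesic. Let $\sigma[x,y]$ be the product of the signs along it, and put
\begin{equation}\label{kernel}
K(x,y)=\begin{cases}
2^{-d_G(x,y)}\sigma[x,y]&\text{if }d_G(x,y)\leq\ell/2,\\
0&\text{otherwise.}
\end{cases}
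\end{equation}
This kernel is real and symmetric, equals $1$ on the diagonal, and equals $A_\sigma/2$ on pairs of adjacent vertices. It is a signed and truncated version of Haagerup's kernel on a tree \cite{Ha79}.

\begin{lemma}\label{local}
Let $m\geq2$ and $F\subset V$ with $|F|\leq m$. Then all eigenvalues of the matrix $(K(x,y))_{x,y\in F}$ are at least $-m\,2^{-\lfloor\ell/m^2\rfloor}$.
\end{lemma}

\begin{proof}
Put $L=\lfloor\ell/m^2\rfloor$, so that $L\leq\ell/2$. Let $H$ be the subgraph of $G$ formed by $F$ and the geodesics between all pairs $x,y\in F$ with $d_G(x,y)\leq L$. It has at most $m^2L\leq\ell$ edges, so it is a forest. Hence there is a function $s$ from the vertices of $H$ to $\{-1,1\}$ such that $\sigma(\{x,y\})=s(x)s(y)$ for every edge of $H$. Define
\[
K'(x,y)=s(x)s(y)2^{-d_H(x,y)},\qquad x,y\in F.
\]
Retain each edge of $H$ independently with probability $1/2$. Then $2^{-d_H(x,y)}$ is the probability that $x$ and $y$ remain connected. The indicator of an equivalence relation is a positive kernel, so $K'$ is positive.

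If $d_G(x,y)\leq L$, then $K'(x,y)=K(x,y)$. Otherwise $d_H(x,y)\geq d_G(x,y)\geq L+1$, and both numbers have modulus at most $2^{-L-1}$. Thus every entry of $K|_{F\times F}-K'$ has modulus at most $2^{-L}$, and its norm is at most $m2^{-L}$.
\end{proof}

\section{The finite graph construction}

Throughout this section, $X$ is a metric space with bounded geometry.

\subsection{Finite sets with no small F\o lner subsets}
For $r>0$, an \emph{$r$-edge} is a pair $\{x,y\}$ of distinct points with $d(x,y)\leq r$. For finite sets $F\subset V\subset X$, let $\partial_V^rF$ be the set of $r$-edges joining $F$ to $V\setminus F$. The next lemma is Elek's theorem that uniform local amenability implies property~A \cite{El21}. We include a proof of the form that we need.

\begin{lemma}\label{weak}
Assume that $X$ does not have property~A. Then there are $r,\eps>0$ such that, for every $n\in\N$, some non-empty finite set $V\subset X$ satisfies
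\begin{equation}\label{expansion}
|\partial^r_VF|>\eps|F|
\qquad\text{for every non-empty }F\subset V\text{ with }|F|\leq n.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the conclusion fails, and fix $r,\eta>0$. Let $\nu\geq1$ bound the number of $r$-edges at any point. Choose $L>0$ with $2\nu/L\leq\eta/2$, and then $\eps>0$ with $2\eps e^L\leq\eta/2$. By assumption, there is $n$ such that every non-empty finite $V\subset X$ contains a non-empty set $F$ with $|F|\leq n$ and $|\partial_V^rF|\leq\eps|F|$.

Call a partition \emph{admissible} if its blocks have at most $n$ elements. Removing sets $F$ as above one after another, we see that
\begin{equation}\label{greedy}
\text{every finite }V\text{ has an admissible partition cutting at most }\eps|V|\text{ }r\text{-edges.}
\end{equation}

\smallskip
\noindent\emph{Step 1. Weighted partitions.}
Let $V\subset X$ be finite, and let $w$ be a probability vector on the $r$-edges of $V$. We claim that some admissible partition of $V$ cuts edges of total weight at most $\eta$. Since $V$ has finitely many partitions, we may assume that $w$ is strictly positive. Points which lie on no edge become singleton blocks. For the other points put $\mu(x)=\sum_{f\ni x}w(f)$, so that $\sum_x\mu(x)=2$.

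Choose $t\in[0,L]$ uniformly at random, and let
\[
V_j=\{x\mid jL\leq t+\log\mu(x)<(j+1)L\},\qquad j\in\Z.
\]
Consider an edge $f=\{x,y\}$ with $\mu(x)\geq\mu(y)$. Since $\mu(y)\geq w(f)$, its endpoints lie in different sets $V_j$ with probability at most
\[
\frac1L\log\frac{\mu(x)}{\mu(y)}\leq\frac{\mu(x)}{L\,w(f)}.
\]
The expected weight of the edges cut in this way is therefore at most $\frac{\nu}{L}\sum_x\mu(x)\leq\eta/2$. Fix $t$ for which this weight is at most $\eta/2$.

Now apply \eqref{greedy} to each non-empty $V_j$. The edges cut inside $V_j$ have total weight at most
\[
\eps|V_j|\max_{V_j}\mu\leq\eps e^L\sum_{x\in V_j}\mu(x).
\]
Summing over $j$ gives at most $2\eps e^L\leq\eta/2$, which proves the claim.

\smallskip
\noindent\emph{Step 2. A positive kernel.}
By Step~1 and the minimax theorem, there is a random admissible partition of $V$ which cuts each $r$-edge with probability at most $\eta$. Split its blocks into their connected components with respect to $r$-edges. This cuts no further edge, and the new blocks have diameter at most $rn$. Let $k_V(x,y)$ be the probability that $x$ and $y$ lie in the same block. Then $k_V$ is positive, equals $1$ on the diagonal, is at least $1-\eta$ on $r$-edges, and vanishes when $d(x,y)>rn$.

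A pointwise limit point of the kernels $k_V$, along an exhaustion of $X$, has the same properties on $X$. As $r$ and $\eta$ were arbitrary, $X$ has property~A. This is a contradiction.
\end{proof}

\subsection{Random walks}
For the rest of this section, assume that $X$ does not have property~A. Fix $r$ and $\eps$ as in Lemma~\ref{weak}, and let $\nu$ bound the number of $r$-edges at any point. Taking $|F|=1$ in \eqref{expansion} shows that $\eps<\nu$. Put
\[
\rho=1-\frac{\eps^2}{4\nu^2}\in(0,1).
\]
For a finite set $V\subset X$, let $P_V$ be the symmetric stochastic matrix on $V$ whose off-diagonal entries are $1/(2\nu)$ on $r$-edges and $0$ elsewhere. Its diagonal entries are at least $1/2$, so $P_V$ is positive semidefinite.

\begin{lemma}\label{return}
If $V$ satisfies \eqref{expansion} and $(\nu+1)^j\leq n$, then $P_V^j(x,y)\leq\rho^j$ for all $x,y\in V$.
\end{lemma}

\begin{proof}
We begin with the usual proof of Cheeger's inequality. Let $f$ be a real function on $V$ supported on at most $n$ points, and let all sums run over the $r$-edges $\{x,y\}$ of $V$. Applying \eqref{expansion} to the sets $\{f^2>t\}$ and integrating over $t>0$ gives
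\[
\eps\|f\|^2\leq\sum|f(x)^2-f(y)^2|
\leq\Big(\sum(f(x)-f(y))^2\Big)^{1/2}\big(2\nu\|f\|^2\big)^{1/2}.
\]
Consequently,
\[
\langle(1-P_V)f,f\rangle=\frac1{2\nu}\sum(f(x)-f(y))^2\geq(1-\rho)\|f\|^2.
\]
Thus $0\leq1_FP_V1_F\leq\rho$ whenever $|F|\leq n$.

Given $x\in V$, let $F$ be the set of points that the walk can reach from $x$ in at most $j$ steps. Then $|F|\leq(\nu+1)^j\leq n$, and so
$P_V^j(x,y)=(1_FP_V1_F)^j(x,y)\leq\rho^j$.
\end{proof}

\subsection{Sparse percolation}

\begin{proof}[Proof of Theorem~\ref{girth}]
Choose $k\in\N$ such that $\theta=D\rho^k\leq1/8$, and put $R=kr$. Given $\ell\geq1$, take $V$ as in Lemma~\ref{weak} for $n=(\nu+1)^{k\ell}$. Write $N=|V|$ and $Q=P_V^k$. The matrix $Q$ is symmetric and stochastic, and $Q(x,y)=0$ if $d(x,y)>R$. By Lemma~\ref{return},
\begin{equation}\label{Qbound}
D^jQ^j(x,y)\leq\theta^j,\qquad x,y\in V,\quad 1\leq j\leq\ell.
\end{equation}
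Form a random graph on $V$ by including each pair $\{x,y\}$ of distinct points, independently, with probability $DQ(x,y)\leq\theta$. Its expected number of edges is
\[
\frac D2\sum_x(1-Q(x,x)),
\]
which lies between $N(D-\theta)/2$ and $ND/2$. We mark two kinds of edges.

First, mark every edge which lies on a cycle of length at most $\ell$. The expected number of cycles of length $j$ is at most $D^j\Tr(Q^j)/(2j)$. By \eqref{Qbound}, the expected number of edges marked in this way is at most
\[
\frac N2\sum_{j\geq3}\theta^j\leq\frac{N\theta}2.
\]

Second, mark an edge if one of its endpoints lies on at least $8D$ other edges. Conditionally on the presence of a given edge, the expected number of other edges at either endpoint is at most $D$. By Markov's inequality, the edge is marked with conditional probability at most $1/4$. The expected number of edges marked in this way is thus at most $ND/8$.

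Altogether, the expected number of unmarked edges is at least
\[
\frac N2\Big(D-2\theta-\frac D4\Big)\geq\frac{ND}4.
\]
Fix an outcome with at least $ND/4$ unmarked edges, and let $G$ be the graph on $V$ formed by them. Its edges have length at most $R$, and it has no cycle of length at most $\ell$. Its average degree is at least $D/2$ and its maximal degree is at most $8D$.
\end{proof}

\section{Proofs of the main results}

Let $X$ be a metric space with bounded geometry and without property~A.

\begin{notation}\label{data}
We fix $R>0$, integers $\ell_n\geq2$ with $\ell_n\rightarrow\infty$, and finite graphs $G_n=(V_n,E_n)$ such that:
\begin{enumerate}[label=(\arabic*)]
\item the sets $V_n\subset X$ are pairwise disjoint, and adjacent vertices are at distance at most $R$;
\item $G_n$ has no cycle of length at most $\ell_n$;
\item $G_n$ has maximal degree at most $2^{14}$, and $|E_n|\geq500|V_n|$.
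\end{enumerate}
To find them, apply Theorem~\ref{girth} with $D=2^{11}$. The resulting graphs $(V,E)$ satisfy $|E|\geq512|V|$. In particular they contain a cycle, so $|V|>\ell$. Having chosen $G_1,\ldots,G_{n-1}$, take such a graph for a very large $\ell=\ell_n$ and remove the vertices which belong to $Z=V_1\cup\cdots\cup V_{n-1}$. This destroys at most $2^{14}|Z|$ edges, which is less than $12|V|$ when $\ell_n$ is large enough.

By Theorem~\ref{signing}, each $G_n$ has a signing whose signed adjacency matrix $A_n$ satisfies
\begin{equation}\label{upper}
A_n\leq256
\end{equation}
as a self-adjoint operator on $\ell^2V_n$. Let $K_n$ be the associated kernel \eqref{kernel}. Since $K_n=A_n/2$ on adjacent pairs,
\begin{equation}\label{lower}
\sum_{x,y\in V_n}A_n(x,y)K_n(x,y)=|E_n|\geq500|V_n|.
\end{equation}
Finally, put $\cP=\prod_n\bB(\ell^2V_n)$. Let $\cQ$ be its quotient by the ideal of sequences tending to zero in norm, and let $q:\cP\rightarrow\cQ$ be the quotient map.
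\end{notation}

\subsection{A completely positive map}
Let $B$ be a unital C$^*$-algebra with a state $\omega$. For $T\in\C_u[X;B]$, define $\Phi_n(T)\in\bB(\ell^2V_n)$ by
\[
\Phi_n(T)(x,y)=K_n(x,y)\,\omega(T(x,y)),\qquad x,y\in V_n.
\]
The entries of these matrices, and the number of non-zero entries in each row and column, are bounded independently of $n$. Hence $(\Phi_n(T))_n\in\cP$. We obtain a unital, linear and $*$-preserving map
\[
\Phi:\C_u[X;B]\rightarrow\cQ,\qquad\Phi(T)=q\big((\Phi_n(T))_n\big).
\]

\begin{lemma}\label{positive}
For all $T_1,\ldots,T_p\in\C_u[X;B]$, the matrix $(\Phi(T_i^*T_j))_{i,j}$ is positive.
\end{lemma}

\begin{proof}
Choose $r$ and $M$ such that all $T_j$ have propagation at most $r$ and entries of norm at most $M$. Let $m\geq2$ bound the cardinality of the balls of radius $r$, and put $\eps_n=m\,2^{-\lfloor\ell_n/m^2\rfloor}$. Then $\eps_n\rightarrow0$.

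Let $\xi_1,\ldots,\xi_p\in\ell^2V_n$. For $z\in X$ and $y\in V_n$, put $b_{z,y}=\sum_j\xi_j(y)T_j(z,y)\in B$. Expanding the matrix products gives
\begin{equation}\label{expand}
\sum_{i,j}\langle\Phi_n(T_i^*T_j)\xi_j,\xi_i\rangle
=\sum_{z\in X}\ \sum_{x,y\in V_n}K_n(x,y)\,\omega(b_{z,x}^*b_{z,y}).
\end{equation}
For fixed $z$, the kernel $(x,y)\mapsto\omega(b_{z,x}^*b_{z,y})$ is positive. It is supported on $F\times F$, where $F$ is the set of points of $V_n$ within distance $r$ of $z$, and $|F|\leq m$. By Lemma~\ref{local}, adding $\eps_n$ times the identity to $K_n|_{F\times F}$ gives a positive kernel. Thus \eqref{schur} shows that the inner sum in \eqref{expand} is at least $-\eps_n\sum_y\|b_{z,y}\|^2$.

For each $y$, at most $m$ of the elements $b_{z,y}$ are non-zero, and each satisfies $\|b_{z,y}\|^2\leq pM^2\sum_j|\xi_j(y)|^2$. Therefore
\[
\sum_{i,j}\langle\Phi_n(T_i^*T_j)\xi_j,\xi_i\rangle\geq-\eps_n\,mpM^2\sum_j\|\xi_j\|^2.
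\]
Since $\eps_n\rightarrow0$, the lemma follows.
\end{proof}

\subsection{The obstruction to lifting}
The next proposition treats the full and the reduced crossed products at the same time.

\begin{proposition}\label{obstruction}
Let $\Gamma$ be a countable non-exact group acting on a non-zero unital C$^*$-algebra $B$. Let $A$ be a unital C$^*$-algebra and $v:\Gamma\rightarrow\cU(A)$ a homomorphism into its unitary group. Assume that there is a u.c.p.\ map $\Theta:A\rightarrow B\rtimes_r\Gamma$ with $\Theta(v_g)=u_g$ for every $g\in\Gamma$. Then $A$ does not have the LLP.
\end{proposition}

\begin{proof}
By Theorem~\ref{known}(1), the space $X=\Gamma$ does not have property~A, so Notation~\ref{data} applies to it. Fix a state $\omega$ on $B$. Let $S$ be the ball of radius $R$ around the identity. It is finite and symmetric, and $x^{-1}y\in S$ whenever $x$ and $y$ are adjacent in some $G_n$.

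\smallskip
\noindent\emph{Step 1. The map to be lifted.}
By Lemmas~\ref{positive} and~\ref{extension}, the composition of $\Phi$ with the homomorphism $\iota$ from \eqref{iota} extends to a u.c.p.\ map $\varphi:B\rtimes_{\max}\Gamma\rightarrow\cQ$. For $s\in\Gamma$, the element $\varphi(u_s)$ is represented by the matrices $\Phi_n(\iota(u_s))$, and
\begin{equation}\label{entries}
\Phi_n(\iota(u_s))(x,y)=K_n(x,y)\qquad\text{if }x,y\in V_n\text{ and }x^{-1}y=s.
\end{equation}
Using \eqref{fell}, define the u.c.p.\ map
\[
\Psi=(\varphi\otimes\id)\circ\Delta\circ\Theta:A\rightarrow\cQ\otimes_{\min}C^*_r(\Gamma).
\]
It satisfies $\Psi(v_s)=\varphi(u_s)\otimes\lambda_s$.

Suppose that $A$ has the LLP, and let $\cS=\Span\{v_s\mid s\in S\}$. The $*$-homomorphism
\[
q\otimes\id:\cP\otimes_{\min}C^*_r(\Gamma)\rightarrow\cQ\otimes_{\min}C^*_r(\Gamma)
\]
is surjective. Hence there is a u.c.p.\ map $\psi:\cS\rightarrow\cP\otimes_{\min}C^*_r(\Gamma)$ with $(q\otimes\id)\circ\psi=\Psi|_{\cS}$. Denote its $n$-th coordinate by $\psi_n:\cS\rightarrow\bB(\ell^2V_n)\otimes C^*_r(\Gamma)$.

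For $s\in S$, let $\tau_s$ be the functional $z\mapsto\tau(z\lambda_s^*)$ on $C^*_r(\Gamma)$, and put
\[
c_{n,s}=(\id\otimes\tau_s)(\psi_n(v_s))\in\bB(\ell^2V_n).
\]
Slice maps commute with $q\otimes\id$, so $q((c_{n,s})_n)=\varphi(u_s)$. As $S$ is finite, we get
\begin{equation}\label{close}
\gamma_n:=\max_{s\in S}\|c_{n,s}-\Phi_n(\iota(u_s))\|\longrightarrow0.
\end{equation}

\smallskip
\noindent\emph{Step 2. A positive kernel on the whole graph.}
By Arveson's extension theorem, $\psi_n$ extends to a u.c.p.\ map from $A$ to $\bB(\ell^2V_n\otimes\ell^2\Gamma)$, which we still call $\psi_n$. For $x,y\in V_n$, put
\[
\zeta_x=\delta_x\otimes\delta_{x^{-1}},\qquad
L_n(x,y)=\langle\psi_n(v_x^*v_y)\zeta_y,\zeta_x\rangle.
\]
Since $\psi_n$ is u.c.p., the kernel $L_n$ is positive and equals $1$ on the diagonal. By \eqref{upper}, the matrix $256-A_n$ is positive semidefinite. Hence \eqref{schur} gives
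\begin{equation}\label{global}
\sum_{x,y\in V_n}A_n(x,y)L_n(x,y)\leq256|V_n|.
\end{equation}

\smallskip
\noindent\emph{Step 3. Comparison along the edges.}
Let $x$ and $y$ be adjacent in $G_n$, and put $s=x^{-1}y\in S$. Then $v_x^*v_y=v_s\in\cS$, so $\psi_n(v_x^*v_y)$ is a $V_n\times V_n$ matrix over $C^*_r(\Gamma)$. Let $z$ be its entry at $(x,y)$. The trace property of $\tau$ gives
\[
L_n(x,y)=\langle z\delta_{y^{-1}},\delta_{x^{-1}}\rangle
=\tau(\lambda_xz\lambda_y^*)=\tau(z\lambda_s^*)=c_{n,s}(x,y).
\]
By \eqref{entries} and \eqref{close}, it follows that $|L_n(x,y)-K_n(x,y)|\leq\gamma_n$. There are at most $2^{14}|V_n|$ ordered pairs of adjacent vertices, so \eqref{lower} yields
\[
\sum_{x,y\in V_n}A_n(x,y)L_n(x,y)\geq(500-2^{14}\gamma_n)|V_n|.
\]
For large $n$, this contradicts \eqref{global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\Gamma$ is not exact, apply Proposition~\ref{obstruction} with $B=\C$, $A=C^*(\Gamma)$ and $\Theta$ the regular representation.
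\end{proof}

\begin{proof}[Proof of Corollary~\ref{novikov}]
By Theorems~\ref{main} and~\ref{known}(1), $\Gamma$ has property~A. Hence it embeds coarsely into a Hilbert space \cite{Yu00} and acts amenably on a compact space \cite{HR00,Oz00}. The latter implies the Novikov conjecture \cite{Hig00}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crossed}]
If $\Gamma$ is exact, then $\ell^\infty(\Gamma)\rtimes_r\Gamma$ is nuclear by Theorem~\ref{known}(1), so it has the LLP. Thus (1) implies (2), and (2) is a special case of (3). Assume (3), and let $A$ be the crossed product which has the LLP. The canonical map $\Theta:A\rightarrow B\rtimes_r\Gamma$ satisfies the hypothesis of Proposition~\ref{obstruction}. Therefore $\Gamma$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{roe}]
One implication is Theorem~\ref{known}(2). For the other, assume that $X$ does not have property~A, and use Notation~\ref{data}. By Lemmas~\ref{positive} and~\ref{extension} with $B=\C$, the map $\Phi$ extends to a u.c.p.\ map $C^*_{u,\max}(X)\rightarrow\cQ$.

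The sets $V_n$ are disjoint, so we can form $T=\bigoplus_nA_n$ and extend it by zero to $\ell^2X$. This is a self-adjoint element of $\C_u[X]$, of propagation at most $R$. By \eqref{upper}, we have $T\leq256$ in $C^*_u(X)$. If the canonical map were injective, the same inequality would hold in $C^*_{u,\max}(X)$, and hence $\Phi(T)\leq256$ in $\cQ$. The largest eigenvalue of $\Phi_n(T)$ would then be at most $256+o(1)$.

On the other hand, let $\xi_n$ be the constant function $|V_n|^{-1/2}$ on $V_n$. By \eqref{lower},
\[
\langle\Phi_n(T)\xi_n,\xi_n\rangle=\frac1{|V_n|}\sum_{x,y\in V_n}K_n(x,y)A_n(x,y)\geq500
\]
for every $n$. This contradiction proves the first assertion. The assertion about groups follows from it and Theorem~\ref{known}(1).
\end{proof}

\end{document}
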